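\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\spc}{sp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Soliton resolution for a dense set of nonlocal equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove soliton resolution for equations of the form
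\[
u_t+(f(u))_x-(Lu)_x=0,
\]
where $f(u)=c_pu^p$ is any energy-subcritical integer power and $L$ is a Fourier multiplier whose symbol lies in a dense subset of the continuous symbols of order $s>0$. Every solution that stays bounded in the energy space decomposes, along a subsequence of any sequence of times tending to infinity, into one fixed free wave and finitely many separating solitary waves. The error tends to zero in the energy norm on the whole line. No smallness, symmetry, decay or spectral hypothesis is made. For a Baire generic symbol we prove a weaker form of resolution, outside a set of times of density zero. The symbols we construct are rough. Their oscillations force sums of space-time frequencies of a limiting solution to avoid a band around the dispersion curve, and only travelling waves can meet this requirement.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the long-time behaviour of large real solutions of
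\begin{equation}\label{eq:main}
u_t+(f(u))_x-(Lu)_x=0,\qquad \widehat{Lu}(\xi)=m(\xi)\widehat u(\xi),
\end{equation}
where $f$ is a power and $m$ grows like $|\xi|^s$. The profile of a solitary wave $u=\phi(x-ct)$ satisfies
\begin{equation}\label{eq:profile}
L\phi+c\phi-f(\phi)=0.
\end{equation}
Building on \cite{Weinstein,ABS,Albert,Zeng}, Arnesen \cite{Arnesen} solved \eqref{eq:profile} for every order $s>0$ and every speed $c>-\inf m$, asking little more of $m$ than continuity. He also proved that the set of energy minimizers is conditionally stable. Behind such results lies a much stronger expectation, the soliton resolution conjecture: a bounded solution should split into solitary waves and radiation.

For large data the conjecture has been approached through complete integrability, for instance for the Korteweg--de Vries equation \cite{ES} and recently for the Benjamin--Ono equation \cite{GGM}. Other results for \eqref{eq:main} concern solutions near solitary waves \cite{PW,MM,KM}, or the mass-critical generalized KdV equation below and near the ground-state mass \cite{crit}. For radial energy-critical waves, resolution is proved in \cite{DKM,JL}. It cannot hold for every symbol in \eqref{eq:main}, since the modified KdV equation has breathers (see \cite{AM}).

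Two earlier lines of work are closest to ours. For Schr\"odinger equations in dimension at least five, Tao \cite{Tao} decomposed every bounded solution into a free wave and finitely many pieces taken from an attractor. He pointed out that the conjecture is then essentially the assertion that the attractor consists of solitons. Komech and Komech \cite{KK} identified the attractor for a Klein--Gordon field with a nonlinearity concentrated at one point. They show that limiting solutions have no spectrum where radiation is possible, while a polynomial enlarges every spectrum that is not a single point.

We obtain a decomposition of Tao's form for \eqref{eq:main}, and prove that all the pieces are solitary waves. The nonlinearity is fixed, and the symbol ranges over a dense subset of the continuous symbols of order $s$. We know of no published large-data result of this kind for a non-integrable equation of the form \eqref{eq:main}.

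The freedom in the symbol is used twice. First we add to $m$ a small term that oscillates very rapidly in $\xi$. In the limit each frequency carries an interval of phase speeds, and the dispersion curve thickens to a band. The band absorbs whatever resonates with it, so at large times $f(u)$ has no space-time spectrum there. Next we modulate the distribution of these phase speeds by small terms $\cos(R\xi)$. Such a term places a faint filtered copy of the solution at distance $R$. The nonlinearity raises the copy to the power $p$, and the result must avoid the band too. Repeating this, we find that long sums of frequencies avoid the band. That forces the spectrum onto a line through the origin, which means that the solution travels.

Several ingredients are borrowed. The spectral strategy is that of \cite{KK}, and the double Duhamel argument is taken from \cite{Tao}. Oscillations are described by Young measures as in \cite{Tartar}, and a continuum of linear modes is a standard model of damping \cite{CL}. That a rough dispersion relation can give very fast linear decay was shown for lattices by Leclerc, Sabri and Sahlsten \cite{LSS}. The use of copies to force rigidity appears to be new.

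Section \ref{sec:results} contains the assumptions and results. Section \ref{sec:avg} introduces the averaged equation, and Section \ref{sec:rigid} proves that its solutions travel. The symbols are constructed in Section \ref{sec:symbols}. The two theorems are proved in Sections \ref{sec:res} and \ref{sec:generic}.

We write $\widehat g(\xi)=\int e^{-ix\xi}g\dd x$, $\langle\xi\rangle=(1+\xi^2)^{1/2}$ and $w(\xi)=\langle\xi\rangle^s$. The multiplier with symbol $g$ is $g(D)$, and $E(t)=e^{itDm(D)}$ is the linear group. The energy space is $X=H^{s/2}(\R)$, with inner product $\langle w(D)\cdot,\cdot\rangle_{L^2}$. We put
\[
\|g\|_*=\sup_{x\in\R}\Big|\int e^{ix\xi}g(\xi)\dd\xi\Big|\le\|g\|_{L^1},
\qquad\text{so that}\qquad \|g(D)\|_{L^1\to L^\infty}\le\|g\|_* .
\]
This norm is unchanged when $g$ is multiplied by $e^{iy\xi}$. For a function $G(t,x)$, $\spc G$ is the support of its space-time Fourier transform, in the variables $(\tau,\xi)$ dual to $(t,x)$.

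\section{Assumptions and main results}\label{sec:results}
Fix $s>0$. Our assumptions are the following.
\begin{itemize}
\item[(A)] The symbol $m$ is real and even, $m/w$ is bounded and uniformly continuous, and $\liminf_{|\xi|\to\infty}m/w>0$.
\item[(B)] $f(u)=c_pu^p$, where $c_p\ne0$ and $p\ge2$ is an integer. If $s<1$, then $p<\frac{1+s}{1-s}$.
\end{itemize}
The symbols satisfying (A) form a set $\M$, which we equip with the norm $\|m\|=\sup|m|/w$. It is an open subset of a Banach space. Adding a constant to $m$ amounts to a change of frame, and afterwards $m$ satisfies the assumptions of \cite{Arnesen}. The upper bound on $p$ is the one in the existence theorem of that paper. With $Y=L^1\cap L^{(p+1)/p}$, it gives $Y\subset H^{-s/2}$ and
\begin{equation}\label{eq:f}
\|f(u)-f(v)\|_Y\le C_0(\|u\|_X+\|v\|_X)^{p-1}\|u-v\|_X .
\end{equation}

A \emph{solution of size $M$} on an interval $I$ is a real, weakly continuous $u\colon I\to X$ that satisfies \eqref{eq:main} in distributions and has $\|u(t)\|_X\le M$. Neither uniqueness nor conservation of energy is assumed. If $p<2s+1$, frequency truncation and the conservation laws give a global solution of finite size for every datum in $X$.

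By a \emph{solitary wave} we mean $\phi(x-ct)$, where the \emph{profile} $\phi\in X\setminus\{0\}$ solves \eqref{eq:profile} and $c\ge-\inf m$. Given $t_n\to\infty$, a \emph{limit solution along $(t_n)$} is a function $v$ such that, for some points $x_n$ and along a subsequence,
\[
u(t_n+t,x_n+\cdot)\wto v(t)\quad\text{in $X$, for every }t\in\R .
\]

\begin{theorem}[Soliton resolution]\label{thm:main}
Assume (B). There is a dense set $\mathcal D\subset\M$ such that the following holds for every $m\in\mathcal D$.
\begin{itemize}
\item[(i)] There is $M_0>0$ such that $\|\phi\|_X\ge M_0$ for every profile $\phi$.
\item[(ii)] If $u$ is a solution of finite size on $[0,\infty)$, then every limit solution of $u$ is zero or a solitary wave.
\item[(iii)] If $u$ is a solution of size $M$ on $[0,\infty)$, there is $u_+\in X$ such that every sequence $t_n\to\infty$ has a subsequence along which
\begin{equation}\label{eq:res}
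\Big\|u(t_n)-E(t_n)u_+-\sum_{j=1}^J\phi_j(\cdot-x_{j,n})\Big\|_X\to0 .
\end{equation}
Here $0\le J\le M^2/M_0^2$, the $\phi_j$ are profiles, and $|x_{j,n}-x_{l,n}|\to\infty$ for $j\neq l$.
\end{itemize}
\end{theorem}

No sequence of times is excluded in (iii). Hence, for every $R$, the distance from $u(t)-E(t)u_+$ to the set of sums of at most $M^2/M_0^2$ profiles, with centres at least $R$ apart, tends to zero as $t\to\infty$.

\begin{theorem}[Resolution for generic symbols]\label{thm:generic}
Assume (B). There is a dense $G_\delta$ set $\mathcal G\subset\M$ with the following property. If $m\in\mathcal G$ and $u$ is a solution of finite size on $[0,\infty)$, then there is a set $\mathcal T\subset[0,\infty)$ of density zero such that every limit solution along times $t_n\notin\mathcal T$ is zero or a solitary wave.
\end{theorem}

\begin{corollary}\label{cor}
If $m\in\mathcal D$, then solutions of size less than $M_0$ scatter in $X$. If moreover $m\ge0$ and the energy $\int(\frac12uLu-\frac{c_p}{p+1}u^{p+1})\dd x$ stays below a negative constant, then $J\geq1$ in \eqref{eq:res}. If $m\in\mathcal D\cup\mathcal G$, there are no breathers: a nonzero solution with $u(t+T,x)=u(t,x-x_0)$ for some $T>0$ and $x_0\in\R$ is a solitary wave.
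\end{corollary}

\begin{remark}
The symbols in $\mathcal D$ satisfy the decay estimates \eqref{eq:P2}--\eqref{eq:P3}, which no smooth symbol does. Thus the Benjamin--Ono symbol, say, is a limit of elements of $\mathcal D$, but we prove nothing about any prescribed smooth symbol. As in \cite{Tao}, the number $J$ and the profiles in \eqref{eq:res} may depend on the subsequence. We do not know whether $\mathcal T$ can be removed from Theorem \ref{thm:generic}.
\end{remark}

The following compactness statement will be used throughout.

\begin{lemma}\label{lem:cpt}
Let $u_n$ be solutions of size $M$, for a bounded sequence of symbols in $\M$, on intervals that exhaust $\R$. Along a subsequence, $u_n(t)\wto v(t)$ in $X$ and $f(u_n(t))\to f(v(t))$ in $L^1_{\rm loc}$ for every $t$. If the symbol is fixed, then $v$ is a solution.

If $g_n(\cdot+y_{j,n})\wto g^j$ in $X$ and $|y_{j,n}-y_{l,n}|\to\infty$ for $j\ne l$, then $\sum_j\|g^j\|_X^2\le\liminf\|g_n\|_X^2$.
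\end{lemma}
\begin{proof}
The equation bounds $\partial_tu_n$ in $H^{-1-s/2}$, so the first part follows from the Arzel\`a--Ascoli and Rellich theorems. For the second, expand $\|g_n-\sum_{j\le J}g^j(\cdot-y_{j,n})\|_X^2\ge0$.
\end{proof}

\section{The averaged equation}\label{sec:avg}
In this section and the next we fix $m_0\in\M$ and $0<\ep<\frac12\liminf m_0/w$. We shall perturb $m_0$ to $m_0+\ep w\beta$, where $|\beta|\le1$. The corresponding band is
\[
\B=\{(\tau,\xi):\xi\ne0,\ |z(\tau,\xi)|<1\},\qquad z(\tau,\xi)=\frac{\tau/\xi-m_0(\xi)}{\ep w(\xi)} .
\]
Let $\varrho(\mu,\xi)$ be smooth and vanish for $|\mu|\geq1$, and put $[\varrho]_\ell=\max_{l\le\ell}\sup|\partial_\mu^l\varrho|$. Integration by parts gives
\begin{equation}\label{eq:ibp}
\Big|\int e^{i\lambda\mu}\varrho(\mu,\xi)\dd\mu\Big|\le C_\ell[\varrho]_\ell(1+|\lambda|)^{-\ell}.
\end{equation}
Define the averaged propagator and its forward and backward Duhamel operators by
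\[
k_\varrho(t,\xi)=\int e^{it\xi(m_0+\ep w\mu)}\varrho(\mu,\xi)\dd\mu,\qquad
K^\pm_\varrho G(t)=\mp\int_{\pm t'>0}\partial_xk_\varrho(t',D)G(t-t')\dd t' .
\]

\begin{lemma}\label{lem:K}
There is a nonincreasing $\kappa\in L^1(0,\infty)$, independent of $\varrho$, such that
\[
\|\partial_xk_\varrho(t,D)g\|_X\le[\varrho]_2\,\kappa(|t|)\,\|g\|_Y .
\]
In particular $K_\varrho^\pm\colon L^\infty Y\to L^\infty X$ has norm at most $C[\varrho]_2$.
\end{lemma}
\begin{proof}
By \eqref{eq:ibp}, $|k_\varrho|\le C[\varrho]_2(1+|t\xi|w)^{-2}$. For $|\xi|\le1$ we use $\|\widehat g\|_{L^\infty}\le\|g\|_{L^1}$ and
\[
\|\xi(1+|t\xi|)^{-2}\|_{L^2(-1,1)}\le C(1+|t|)^{-3/2}.
\]
For $|\xi|\ge1$ we use $\|\widehat g\|_{L^{p+1}}\le C\|g\|_Y$ and H\"older's inequality with $\frac1a=\frac12-\frac1{p+1}$. By scaling,
\[
\big\||\xi|^{1+s/2}(1+|t||\xi|^{1+s})^{-2}\big\|_{L^a(|\xi|\ge1)}\le C\min(|t|^{-\alpha},|t|^{-2}),\qquad \alpha=\frac{1+s/2+1/a}{1+s}.
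\]
Assumption (B) says that $1/a<s/2$, so $\alpha<1$. Take $\kappa(t)=C\min(t^{-\alpha},t^{-3/2})$.
\end{proof}

If $G\in L^\infty Y$, the spatial transform $\widehat G(t,\xi)$ is bounded, and continuous in $\xi$. Testing with products $g(\tau)\psi(\xi)$ shows that $\spc G$ is the closure of the set of $(\tau,\xi)$ such that $\xi\neq0$ and $\tau$ is in the spectrum of $t\mapsto\widehat G(t,\xi)$. For fixed $\xi\ne0$ the function $z$ is affine in $\tau$. Hence, for $h\in H^1(\R)$, $h(z(\cdot,\xi))$ is the Fourier transform of a kernel of $L^1$ norm at most $C\|h\|_{H^1}$. We write $h(Z)$ for the operator that applies this multiplier to $\widehat G(\cdot,\xi)$ for each $\xi$. For $\psi\in C_c^\infty(\R\setminus\{0\})$,
\begin{equation}\label{eq:hZ}
\|\psi(D)h(Z)G\|_{L^\infty X}\le C_\psi\|h\|_{H^1}\|G\|_{L^\infty Y}.
\end{equation}
Let $\varrho=\ep w(\xi)\psi(\xi)r(\mu)$. Computing the time integrals, we find that
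\begin{equation}\label{eq:jump}
K^-_\varrho-K^+_\varrho=2\pi i\operatorname{sgn}(D)\psi(D)r(Z),
\end{equation}
and that for $z\notin\operatorname{supp}r$ the multiplier of $K^+_\varrho$ equals
\begin{equation}\label{eq:cauchy}
\psi(\xi)\,Sr(z),\qquad\text{where }Sr(z)=\int\frac{r(\mu)}{\mu-z}\dd\mu .
\end{equation}

We now choose the distribution of the values of $\beta$. Fix a smooth probability density $\varrho_0(\mu)$ that is positive exactly on $(-1,1)$. Let $\cR$ be the vector space of real $\varrho\in C_c^\infty((-\frac12,\frac12)\times(\R\setminus\{0\}))$ that are even in $\xi$ and satisfy $\int\varrho\dd\mu=0$ for every $\xi$. Fix a sequence $(\varrho_j)_{j\ge1}$ that is dense in $\cR$ for $[\cdot]_2$, and in which each term occurs infinitely often. Put $\delta_0=1$, and choose $0<\delta_j\le2^{-j}$ with $\delta_j[\varrho_j]_j\le2^{-j-1}\min_{|\mu|\le1/2}\varrho_0$. Then
\begin{equation}\label{eq:delta}
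\sum_{j\ge0}\delta_j[\varrho_j]_\ell<\infty\qquad\text{for every }\ell .
\end{equation}
For integers $\nu\ge2$ let
\[
\rho_\nu(\mu,\xi)=\varrho_0(\mu)+\sum_{j=1}^\nu\delta_j\varrho_j(\mu,\xi)\cos(\nu^j\xi).
\]
This is a probability density in $\mu$, and $\rho_\nu\ge\varrho_0/2$. Define $Q_\nu(\vartheta,\xi)\in[-1,1]$ for $0\le\vartheta\le1$ by $\int_{-1}^{Q_\nu}\rho_\nu\dd\mu=\vartheta$, and extend it to be even and $2$-periodic in $\vartheta$. It is continuous, even in $\xi$, and independent of $\xi$ for large $|\xi|$. Therefore
\[
\beta_{\nu,R}(\xi)=Q_\nu(R\langle\xi\rangle,\xi)
\]
is even and uniformly continuous, and $m_0+\ep w\beta_{\nu,R}\in\M$.

\begin{lemma}\label{lem:avg}
If $H$ is continuous with compact support in $[-1,1]\times\R$, then
\[
\Big\|H(\beta_{\nu,R}(\xi),\xi)-\int H(\mu,\xi)\rho_\nu(\mu,\xi)\dd\mu\Big\|_*\to0\qquad\text{as }R\to\infty .
\]
\end{lemma}
\begin{proof}
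The function $H(Q_\nu(\vartheta,\xi),\xi)-\int H\rho_\nu\dd\mu$ is continuous, and periodic with mean zero in $\vartheta$. It is thus a uniform limit of finite sums $\sum_{l\ne0}g_l(\xi)e^{i\pi l\vartheta}$, with $g_l$ smooth and supported in a fixed compact set. On that set the phase $x\xi+\pi lR\langle\xi\rangle$ has second derivative of size at least $cR$. By van der Corput's lemma, $\|g_le^{i\pi lR\langle\xi\rangle}\|_*=O(R^{-1/2})$.
\end{proof}

Fix real even functions $\psi_l\in C_c^\infty(\R\setminus\{0\})$ and $\chi_l\in C_c^\infty(-1,1)$, with $\psi_l(\xi)=1$ for $1/l\le|\xi|\le l$ and $\chi_l(\mu)=1$ for $|\mu|\le1-1/l$. Let $u$ be a solution, extended by zero outside its interval, and let $F=f(u)$. We measure how far $u$ is from solving the averaged equation by
\[
e_\nu(t)=\sum_{l=1}^\nu\Big(\sum_\pm\|\psi_l(D)u(t)-K^\pm_{\psi_l\rho_\nu}F(t)\|_{L^\infty}+\|(K^+_{\chi_l\psi_l}-K^-_{\chi_l\psi_l})F(t)\|_{L^\infty}\Big).
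\]
Let $\A_\nu$ consist of the $2\nu$ functions $\psi_l(\xi)$ and $\chi_l(\mu)\psi_l(\xi)/\rho_\nu(\mu,\xi)$, $l\le\nu$. Once $R$ is chosen, we associate with $A\in\A_\nu$ the multiplier $a(\xi)=A(\beta_{\nu,R}(\xi),\xi)$.

\begin{lemma}\label{lem:duhamel}
Let $m\in\M$ and $T<\infty$, and suppose that
\begin{equation}\label{eq:close}
\int_{-T}^T\big\|\xi\big(a\,e^{it\xi m}-k_{A\rho_\nu}(t,\xi)\big)\big\|_*\dd t\le\eta\qquad\text{for all }A\in\A_\nu .
\end{equation}
If $u$ is a solution of size $k$ on $[0,T]$ and $u_T=E(-T)u(T)$, then for $t\in[0,T]$
\[
e_\nu(t)\le4\nu C_0k^p\eta+\sum_{A\in\A_\nu}\big(\|a(D)E(t)u(0)\|_{L^\infty}+\|a(D)E(t)u_T\|_{L^\infty}\big).
\]
The same holds for $T=\infty$, provided $E(-t)u(t)$ has a weak limit $u_\infty$.
\end{lemma}
\begin{proof}
By the triangle inequality, $e_\nu(t)\le\sum_{A,\pm}\|a(D)u(t)-K^\pm_{A\rho_\nu}F(t)\|_{L^\infty}$. Duhamel's formula gives
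\begin{align*}
a(D)u(t)&=a(D)E(t)u(0)-\int_0^t\partial_xa(D)E(t')F(t-t')\dd t'\\
&=a(D)E(t)u_T+\int_{t-T}^0\partial_xa(D)E(t')F(t-t')\dd t' .
\end{align*}
Replacing $a(D)E(t')$ by $k_{A\rho_\nu}(t',D)$ in either integral costs at most $C_0k^p\eta$ in $L^\infty$, and produces $K^\pm_{A\rho_\nu}F(t)$. If $T=\infty$, use the second formula with a finite endpoint and pass to the limit at each fixed $x$. The integral converges absolutely by \eqref{eq:close} and \eqref{eq:ibp}.
\end{proof}

\section{Rigidity for the averaged equation}\label{sec:rigid}
Fix $\varphi_l\in C_c^\infty(\R^2)$, supported in $|t|\le l$, such that only the zero distribution vanishes on all of them. For a solution $u$ with symbol $m$, put
\[
d_k(u)=\inf_{c\ge-\inf m}\ \max_{l\le k}\frac1{\langle c\rangle}\Big|\iint u\,(\partial_t+c\partial_x)\varphi_l\dd x\dd t\Big|,\qquad
D_k(t_0)=\sup_{x_0}d_k\big(u(t_0+\cdot,x_0+\cdot)\big).
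\]

\begin{lemma}\label{lem:defect}
Let $u$ be a solution of finite size on $[0,\infty)$ and let $t_n\to\infty$. If $\limsup_nD_k(t_n)\le1/k$ for all large $k$, then every limit solution along $(t_n)$ is zero or a solitary wave.
\end{lemma}
\begin{proof}
A limit solution $v$ has $d_k(v)\le1/k$. Take almost minimizing speeds $c_k$ and a limit point $c\in[-\inf m,\infty]$. If $c=\infty$, then $v_x=0$, so $v=0$. Otherwise $v=\phi(x-ct)$. As $v$ is a solution, $L\phi+c\phi-f(\phi)$ is a constant in $H^{-s/2}$, hence zero.
\end{proof}

The rest of the section is devoted to the next result, which is the heart of the paper.

\begin{proposition}\label{prop:rigid}
For every integer $k\geq1$ there is $\nu\ge k$, depending also on $m_0$ and $\ep$, with the following property. Let $m\in\M$ with $\|m-m_0\|\le\ep+1/\nu$, and let $u$ be a solution of size $k$ on an interval containing $[t_0-\nu,t_0+\nu]$. Then
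\[
\int_{t_0-\nu}^{t_0+\nu}e_\nu(t)\dd t\le\frac1\nu\quad\Longrightarrow\quad D_k(t_0)\le\frac1k .
\]
\end{proposition}

Suppose that this fails for some $k$. After translations we obtain, for all large $\nu$, symbols $m_\nu$ and solutions $u_\nu$ that satisfy the hypotheses with $t_0=0$, and for which
\begin{equation}\label{eq:contra}
d_k(u_\nu)>1/k .
\end{equation}
Let $\bn=(n_1,n_2,\dots)$ range over the finitely supported integer sequences, and let $\be_j$ be the unit vectors. By Lemma \ref{lem:cpt} and a diagonal argument we may assume that
\[
u_\nu\Big(t,\cdot+\sum_jn_j\nu^j\Big)\wto v_\bn(t)\qquad\text{for all $\bn$ and $t$}.
\]
The shifts belonging to different $\bn$ diverge from each other, so
\begin{equation}\label{eq:bessel}
\sum_\bn\|v_\bn(t)\|_X^2\le k^2 .
\end{equation}
We write $F_\bn=f(v_\bn)$.

\begin{lemma}\label{lem:system}
For every $\bn$ we have $\spc F_\bn\cap\B=\emptyset$. Moreover, for both signs and almost every $t$,
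\begin{equation}\label{eq:system}
v_\bn=K^\pm_{\varrho_0}F_\bn+\frac12\sum_{j\ge1}\delta_jK^\pm_{\varrho_j}\big(F_{\bn+\be_j}+F_{\bn-\be_j}\big).
\end{equation}
\end{lemma}
\begin{proof}
The multiplier $\cos(\nu^j\xi)$ is the average of the translations by $\pm\nu^j$. By \eqref{eq:ibp}, $\partial_xk_{\psi_l\varrho_j}(t,D)$ is convolution with a continuous function that vanishes at infinity and is bounded by $C_l[\varrho_j]_2(1+|t|)^{-2}$. The same is true of $\partial_xk_{\chi_l\psi_l}(t,D)$, with bound $C_l(1+|t|)^{-2}$. The translates of $f(u_\nu)$ are bounded in $L^\infty L^1$ and converge in $L^1_{\rm loc}$ at each time. Using \eqref{eq:delta}, we may therefore pass to the limit pointwise in each expression that occurs in $e_\nu$.

Since $e_\nu\to0$ in $L^1_{\rm loc}$, we obtain \eqref{eq:system} with $\psi_l(D)$ applied to both sides. By \eqref{eq:jump} we also obtain $\psi_l(D)\chi_l(Z)F_\bn=0$. Now let $l\to\infty$.
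\end{proof}

The next lemma says that the distant sites carry faithful linear copies. We need both signs in \eqref{eq:system} to show that nothing else ever arrives there.

\begin{lemma}\label{lem:copy}
Let $\varrho$ be a term of the sequence $(\varrho_j)_{j\geq1}$, and let $j\to\infty$ through the indices with $\varrho_j=\varrho$. Then, for every $\bn$,
\[
2\delta_j^{-1}v_{\bn+\be_j}\to K^+_\varrho F_\bn\qquad\text{in }L^\infty X .
\]
\end{lemma}
\begin{proof}
Let $y_j(t)=\sup\{\|v_\bn(t)\|_X:n_j\ne0\}\le k$. Each $\bn$ has finite support, so \eqref{eq:bessel} gives $y_j(t)\to0$ for every $t$. If $n_j\ne0$, then every index on the right of \eqref{eq:system}, except possibly $\bn\pm\be_j$, has nonzero $j$th coordinate. By \eqref{eq:f}, \eqref{eq:delta} and Lemma \ref{lem:K}, for both signs and almost every $t$,
\begin{equation}\label{eq:volterra}
y_j(t)\le C_1\int_0^\infty\kappa(t')y_j(t\mp t')^p\dd t'+C_1\delta_j ,
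\end{equation}
with $C_1$ independent of $j$. Choose $r>0$ with $C_1\|\kappa\|_{L^1}r^{p-1}\le\frac12$. By dominated convergence,
\[
h_j:=C_1\delta_j+C_1\int_\R\kappa(|t'|)y_j(t')^p\dd t'\to0 .
\]
Take $j$ so large that $h_j<r/2$. Since $\kappa$ is nonincreasing, the upper sign in \eqref{eq:volterra} gives, for almost every $t>0$,
\[
y_j(t)\le \bar y_j(t):=h_j+C_1\int_0^t\kappa(t-t')y_j(t')^p\dd t' .
\]
The function $\bar y_j$ is continuous, and if $\bar y_j\le r$ on $[0,t]$, then $\bar y_j(t)\le h_j+r/2<r$. Hence $y_j\le r$ almost everywhere on $(0,\infty)$. The lower sign gives the same on $(-\infty,0)$. Returning to \eqref{eq:volterra}, we get $\|y_j\|_{L^\infty}\le2C_1\delta_j$.

Now fix $\bn$. For large $j$ we have $n_j=0$, and \eqref{eq:system} at $\bn+\be_j$ reads
\[
v_{\bn+\be_j}=\tfrac12\delta_jK^+_\varrho F_\bn+O(\delta_j^p)\quad\text{in }L^\infty X. \qedhere
\]
\end{proof}

Let $\cS$ be the closure in $L^\infty Y$ of the set of real multiples of the functions $F_\bn$. By Lemma \ref{lem:system},
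\begin{equation}\label{eq:gap}
\spc G\cap\B=\emptyset\qquad\text{for every }G\in\cS .
\end{equation}
Call a \emph{filter} any finite sum of operators $\psi(D)h(Z)$, with $h\in C_c^\infty(\R)$ real and $\psi\in C_c^\infty(\R\setminus\{0\})$ real and even. Since $z(-\tau,-\xi)=z(\tau,\xi)$, filters preserve real functions.

\begin{lemma}\label{lem:filter}
If $G\in\cS$ and $\Phi$ is a filter, then $f(\Phi G)\in\cS$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:copy}, \eqref{eq:f} and homogeneity, $f(K^+_{\varrho_j}F_\bn)\in\cS$ for all $j\geq1$ and $\bn$. By Lemma \ref{lem:K} and density, $f(K^+_\varrho G)\in\cS$ for all $\varrho\in\cR$ and $G\in\cS$. As $\cR$ is a vector space, it is enough to approximate $\psi(D)h(Z)G$ in $L^\infty X$ by functions $K^+_\varrho G$.

Take $\varrho=\ep w\psi r$, where $r\in C_c^\infty(-\frac12,\frac12)$ is real with mean zero. Let $\zeta$ be smooth, zero for $|z|\le\frac34$, and one for $|z|\ge\frac78$. By \eqref{eq:gap}, $(1-\zeta)(Z)G=0$. Hence \eqref{eq:cauchy} and \eqref{eq:hZ} give
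\[
\|K^+_\varrho G-\psi(D)h(Z)G\|_{L^\infty X}\le C\|Sr-h\|_{H^1(U)},\qquad U=\{z\in\R:|z|>\tfrac34\}.
\]
It remains to see that the functions $Sr$ are dense in the real space $H^1(U)$.

Suppose a bounded functional $\Lambda$ annihilates them, and extend it complex linearly. The function $\mu\mapsto\Lambda((\mu-\cdot)^{-1})$ is holomorphic on the connected set $\mathbb C\setminus\overline U$. It is constant on $(-\frac12,\frac12)$ and tends to zero as $\mu\to i\infty$, so it vanishes identically. The functions $(\mu-\cdot)^{-1}$ with $\mu\notin\R$ span a dense subspace of $H^1(\R)$, as one sees by taking Fourier transforms. Thus $\Lambda=0$.
\end{proof}

\begin{lemma}\label{lem:line}
Every nonzero $G\in\cS$ has the form $G_0(x-ct)$, where $c+m_0(\xi)\ge\ep w(\xi)$ for all $\xi$.
\end{lemma}
\begin{proof}
We write points of the frequency plane as $a=(\tau_a,\xi_a)$.

\emph{Step 1: if an open set $V$ meets $\spc G$, then the $\xi$-coordinates of $V\cap\spc G$ contain an interval.} Choose a test function supported in $V$ on which the space-time transform of $G$ does not vanish. The pairing is the integral over $\xi$ of the pairing in $\tau$ at fixed $\xi$. The latter is continuous in $\xi$, and therefore nonzero on an interval.

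\emph{Step 2: if $a,b\in\spc G$, $N=p^\ell$ and $0\le j<N$, then}
\begin{equation}\label{eq:sums}
(N-j)a+jb\notin\B .
\end{equation}
Let $P$ be the closure of the union of the sets $\spc G\times\spc G$ over all $G\in\cS$. Since $\B$ is open, no component of a pair in $P$ lies in $\B$. We claim that for $0\le d<p$,
\begin{equation}\label{eq:P}
(a,b)\in P\quad\Longrightarrow\quad\big(pa+d(b-a),\ pa+(d+1)(b-a)\big)\in P .
\end{equation}
Iterating this $\ell$ times gives \eqref{eq:sums}.

By Step 1 and closure, it is enough to prove \eqref{eq:P} when $a,b\in\spc G$, $\xi_a\xi_b\ne0$ and $\xi_a/\xi_b$ is irrational. Given a small $\gamma>0$, choose a filter whose multiplier equals one near $\pm a,\pm b$ and is supported within $\gamma$ of these four points. Then
\[
\Phi G=W_a+\overline{W_a}+W_b+\overline{W_b},
\]
where $W_a$ and $W_b$ are bounded and have spectra within $\gamma$ of $a$ and $b$. They are nonzero by Step 1, and real-analytic on $\R^2$ because their spectra are compact.

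The integer combinations of $a$ and $b$ are distinct. So, for $0\le d\le p$ and small $\gamma$, the only term of $(\Phi G)^p$ with spectrum near $(p-d)a+db$ is $\binom pdW_a^{p-d}W_b^d$. This term is nonzero, being a product of nonzero analytic functions. Hence $f(\Phi G)$, which lies in $\cS$ by Lemma \ref{lem:filter}, has spectrum within $p\gamma$ of each point $(p-d)a+db$. Letting $\gamma\to0$ proves \eqref{eq:P}.

\emph{Step 3: adjusting the sums.} Let $a,b\in\spc G$ with $\xi_a>0>\xi_b$, and let the segment $[a,b]$ cross the $\tau$-axis at $(\tau_0,0)$. Let $\gamma>0$ be small, and let $\xi_N=o(N)$ be given. By Step 1, the points of $\spc G$ within $\gamma$ of $a$ have $\xi$-coordinates filling a neighbourhood of some $\xi^*>0$. Define $\lambda\in(0,1)$ by $(1-\lambda)\xi^*+\lambda\xi_b=0$, and put $j=\lfloor\lambda N\rfloor$. Then
\[
\frac{\xi_N-j\xi_b}{N-j}\to\xi^*.
\]
For large $N=p^\ell$, the left side is therefore the $\xi$-coordinate of some $a'\in\spc G$ within $\gamma$ of $a$. By \eqref{eq:sums},
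\begin{equation}\label{eq:point}
(\tau_N,\xi_N):=(N-j)a'+jb\notin\B,\qquad|\tau_N-N\tau_0|\le C\gamma N ,
\end{equation}
where $C$ depends only on $a$ and $b$.

\emph{Step 4: conclusion.} The set $\spc G$ is symmetric, and its points off the $\tau$-axis are dense in it. If it is not contained in a line through the origin, we can choose $a,b$ as in Step 3 with $\tau_0\ne0$. Replacing $(a,b)$ by $(-b,-a)$ if necessary, we have $\tau_0>0$. Choose $\xi_N>0$ with $\xi_Nm_0(\xi_N)=N\tau_0$. By (A), $\xi_N=O(N^{1/(1+s)})$ and $\xi_Nw(\xi_N)\ge N\tau_0/\|m_0\|$. Hence
\[
|z(\tau_N,\xi_N)|=\frac{|\tau_N-N\tau_0|}{\ep\xi_Nw(\xi_N)}\le\frac{C\gamma\|m_0\|}{\ep\tau_0}<1
\]
for small $\gamma$. This contradicts \eqref{eq:point}.

So $\spc G$ lies on a line $\tau=-c\xi$. Each bounded function $\widehat G(\cdot,\xi)$ is then a multiple of $e^{-ic\xi t}$, and $G=G_0(x-ct)$. Finally, apply Step 3 with $b=-a$ and a constant sequence $\xi_N=\xi>0$. It shows that $(-c\xi,\xi)\notin\B$, that is, $|c+m_0(\xi)|\ge\ep w(\xi)$. Since $m_0$ is even, continuous and tends to infinity, the absolute value can be removed.
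\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
If $v_{\mathbf 0}=0$, then $d_k(u_\nu)\to0$, contrary to \eqref{eq:contra}. Otherwise $F_{\mathbf 0}$, and hence $|v_{\mathbf 0}|$, travels with a speed $c$ as in Lemma \ref{lem:line}. All the $F_\bn$ travel, and the operators $K^+_{\varrho_j}$ commute with translations. So \eqref{eq:system} expresses $v_{\mathbf 0}$ as a series of travelling functions, absolutely convergent in $L^\infty X$.

For $c'\ne c$, the sum of the terms with speed $c'$ is the weak limit of $v_{\mathbf 0}(t,\cdot+c't)$ as $t\to\infty$. This limit is zero, because $|v_{\mathbf 0}|$ is an $L^2$ function travelling with speed $c$. Thus $(\partial_t+c\partial_x)v_{\mathbf 0}=0$.

We have $c+m_\nu\ge(c+m_0-\ep w)-w/\nu$. The bracket is nonnegative, and comparable to $w$ at infinity. Hence $c\ge-\inf m_\nu-O(1/\nu)$. Using the speed $\max(c,-\inf m_\nu)$ in the definition of $d_k$, we again find $d_k(u_\nu)\to0$, a contradiction.
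\end{proof}

\section{Construction of the symbols}\label{sec:symbols}
We now superpose infinitely many perturbations. Each one will damp, at long times, the error left by the previous one.

Let $\sum_N\theta_N^2=1$ be a smooth, even, dyadic partition of unity, where $N=1,2,4,\dots$. Here $\theta_1$ is supported in $|\xi|\le2$, and $\theta_N$ in $N/2\le|\xi|\le2N$ for $N\geq2$. Put
\[
a_N=N^{-2-s}\xi^2w\theta_N^2,\qquad \sigma=\frac{p-1}{p+1}.
\]
By (B) we have $\frac13\le\sigma<s$. Fix $\gamma>0$ with $(1+\gamma)\sigma<s$.

\begin{proposition}\label{prop:symbols}
There is a dense set $\mathcal D$ of symbols $m\in\M$ with the following properties.
\begin{itemize}
\item[(a)] For every $k\geq1$ there are $m_0,\ep,\nu,R$ such that $\nu$ is given by Proposition \ref{prop:rigid}, $\|m-m_0\|\le\ep+1/\nu$, and \eqref{eq:close} holds with $T=\infty$ and $\eta=(9C_0k^p\nu^3)^{-1}$.
\item[(b)] The following quantities are finite:
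\begin{gather}
\int_\R(1+|t|)\|a_1e^{it\xi m}\|_*\dd t,\label{eq:P2}\\
\sum_{N\ge2}N^{s-\gamma}\int_\R(1+N^{1+s}|t|)^6\|a_Ne^{it\xi m}\|_*\dd t,\label{eq:P3}\\
\sum_{N\ge1}N^{-2}\int_\R(1+|t|)^2\|\theta_N^2e^{itm}\|_*\dd t.\label{eq:P4}
\end{gather}
\end{itemize}
\end{proposition}
\begin{proof}
Let $m^{(0)}\in\M$, and let $0<\ep_1<\frac14\liminf m^{(0)}/w$ be arbitrary. We construct
\[
m^{(k)}=m^{(k-1)}+\ep_kw\beta_k,\qquad\beta_k=\beta_{\nu_k,R_k},\qquad m=\lim_km^{(k)}.
\]
At level $k$ the symbol $m^{(k-1)}$ and the number $\ep_k$ are known. We first take $\nu_k$ from Proposition \ref{prop:rigid}, applied with $m_0=m^{(k-1)}$ and $\ep=\ep_k$. We then choose $\ep_{k+1}\le\min(\ep_k/4,1/(2\nu_k))$, and only after that $R_k$. Any such choices respect the condition on $\ep$ in Section \ref{sec:avg}. They also give $\|m-m^{(0)}\|\le2\ep_1$ and $\|m-m^{(k-1)}\|\le\ep_k+1/\nu_k$.

We treat (a) and (b) together. A \emph{family} consists of amplitudes $A_y(\mu,\xi)$, smooth and compactly supported in $[-1,1]\times\R$, and of functions $\lambda_y(\xi)$ equal to $t\xi$ or $t$. The parameter $y$ consists of $t\in\R$ and a discrete index, and $\mathrm dy$ is the product of Lebesgue and counting measure. We require that
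\begin{equation}\label{eq:family}
\iint\max_{l\le8}\sup_\mu|\partial_\mu^lA_y|\,(1+|\lambda_y|w)^{-8}\dd\xi\dd y<\infty .
\end{equation}
To level $k$ we assign the family $A_y=\xi A$, $\lambda_y=t\xi$, indexed by $A\in\A_{\nu_k}$, with the tolerance $\eta$ stated in (a). To level $1$ we also assign the three families in (b), with tolerance $\eta=1$. Their amplitudes include the weights in $t$ and $N$, and do not depend on $\mu$. Condition \eqref{eq:family} holds in each case. For \eqref{eq:P2} this uses the factor $\xi^2$ in $a_1$, and for \eqref{eq:P3} it reduces to $\sum_NN^{-\gamma}<\infty$.

Consider a family of level $k$, and put $a_y(\xi)=A_y(\beta_k(\xi),\xi)$. For $l\ge k$ define
\[
G_l(y,\xi)=\int A_y^{(l)}\,e^{i\lambda_y(m^{(l-1)}+\ep_lw\mu)}\rho_{\nu_l}(\mu,\xi)\dd\mu,
\]
where $A^{(k)}_y=A_y$, and $A^{(l)}_y=a_y$ for $l>k$. Then $G_l$ does not depend on $R_l$. By \eqref{eq:ibp} and \eqref{eq:family}, $\iint|G_l|\dd\xi\dd y<\infty$. With $\Theta=\int e^{i\lambda_y\ep_{l+1}w\mu}\rho_{\nu_{l+1}}\dd\mu$, we have
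\begin{equation}\label{eq:tele}
G_{l+1}-G_l=G_l(\Theta-1)+\big(a_ye^{i\lambda_ym^{(l)}}-G_l\big)\Theta .
\end{equation}
We estimate both terms in the norm $\int\|\cdot\|_*\dd y$. The bounds must not involve $\nu_{l+1}$, which has not yet been chosen.

Since $|\Theta-1|\le\min(2,\ep_{l+1}|\lambda_y|w)$, the first term tends to zero as $\ep_{l+1}\to0$, by dominated convergence. Now fix $\ep_{l+1}$ and put $\Theta_j=\int e^{i\lambda_y\ep_{l+1}w\mu}\varrho_j\dd\mu$. Multiplication by a cosine does not increase $\|\cdot\|_*$. The norm of the second term is thus at most
\[
\sum_{j\ge0}\delta_j\int\big\|\big(a_ye^{i\lambda_ym^{(l)}}-G_l\big)\Theta_j\big\|_*\dd y .
\]
Apply Lemma \ref{lem:avg} with $H=A_y^{(l)}e^{i\lambda_y(m^{(l-1)}+\ep_lw\mu)}\Theta_j$. It shows that each integrand tends to zero as $R_l\to\infty$. By \eqref{eq:ibp}, the integrand is at most
\[
C(\ep_{l+1})[\varrho_j]_8\int\sup_\mu|A_y|\,(1+|\lambda_y|w)^{-8}\dd\xi .
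\]
So the sum tends to zero, by \eqref{eq:delta}, \eqref{eq:family} and dominated convergence.

There are finitely many families of level at most $l$. We can therefore choose $\ep_{l+1}$, and then $R_l$, so that $\int\|G_{l+1}-G_l\|_*\dd y\le2^{-l}\eta$ for each of them. For every $y$, $G_l(y,\cdot)\to a_ye^{i\lambda_ym}$ in $L^1$. Fatou's lemma gives
\[
\int\|a_ye^{i\lambda_ym}-G_k\|_*\dd y\le\eta .
\]
This is (a) for the first kind of family. For the second kind it implies (b), since $\iint|G_1|\dd\xi\dd y<\infty$.
\end{proof}

\section{Resolution in the energy space}\label{sec:res}
Throughout this section $m\in\mathcal D$, $u$ is a solution of size $M$ on $[0,\infty)$, and $F=f(u)$.

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
By \eqref{eq:P4}, the image of the measure $\theta_N^2\dd\xi$ under $m$ has a $C^2$ density. This density vanishes below $\inf m$, so it vanishes to second order there. Hence $(m-\inf m)^{-2}$ is locally integrable. A profile satisfies $|\widehat\phi|\le|\widehat{f(\phi)}|/(m-\inf m)$ almost everywhere. We use $f(\phi)\in L^1$ at bounded frequencies, and $f(\phi)\in H^{-s/2}$ at high frequencies. This gives $\|\phi\|_X\le C\|f(\phi)\|_Y\le C\|\phi\|_X^p$.
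\end{proof}

\begin{lemma}\label{lem:free}
For $\phi,\phi'\in L^2$,
\begin{equation}\label{eq:decay}
\sup_y|\langle E(t)\phi,\phi'(\cdot-y)\rangle|\to0\qquad\text{as }|t|\to\infty .
\end{equation}
Moreover, $g(t)=E(-t)u(t)$ converges weakly in $X$ to some $u_+$ as $t\to\infty$.
\end{lemma}
\begin{proof}
By \eqref{eq:P2} and \eqref{eq:P3}, the Lipschitz function $t\mapsto\|a_Ne^{it\xi m}\|_*$ is integrable, so it tends to zero. This proves \eqref{eq:decay} when $\phi=a_N(D)\phi_1$ and $\phi_1,\phi'\in L^1\cap L^2$. Such functions span dense subspaces of $L^2$.

Next, $g'=-E(-t)\partial_xF$. If $\widehat\phi=\xi^{-1}a_N\widehat{\phi_1}$ with $\phi_1\in L^1\cap L^2$, then $|\langle g'(t),\phi\rangle|\le C\|a_Ne^{it\xi m}\|_*$, which is integrable. These $\phi$ also span a dense subspace, and $g$ is bounded in $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
Let $k\ge M$, and take $m_0,\ep,\nu,R$ from Proposition \ref{prop:symbols} (a). Apply Lemma \ref{lem:duhamel} with $T=\infty$. The free waves in that lemma tend to zero by \eqref{eq:decay}, since each $a$ is in $L^2$. Thus $\limsup_{t\to\infty}e_\nu(t)\le\frac49\nu^{-2}$. Proposition \ref{prop:rigid} then gives $D_k(t_0)\le1/k$ for all large $t_0$, and Lemma \ref{lem:defect} applies.
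\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (iii)]
Put $b(t)=u(t)-E(t)u_+$, and let $t_n\to\infty$. By \eqref{eq:decay}, translates of $b(t_n+t)$ and of $u(t_n+t)$ have the same weak limits.

We extract profiles successively, writing
\[
r_n=b(t_n)-\sum_{j=1}^J\phi_j(\cdot-x_{j,n}),\qquad r_n(\cdot+x_{j,n})\wto0 ,
\]
and starting with $J=0$. Suppose that some translates $r_n(\cdot+y_n)$ have a nonzero weak limit along a subsequence. Then $y_n$ diverges from each $x_{j,n}$, so this is also the weak limit of $u(t_n,\cdot+y_n)$. By (ii) it is a profile, and we add it to the list. By (i) and Lemma \ref{lem:cpt}, the process stops with $J\le M^2/M_0^2$. Along the final subsequence,
\begin{gather}
r_n(\cdot+y_n)\wto0\quad\text{for every sequence }(y_n),\label{eq:vanish}\\
b(t_n+t,\cdot+x_{j,n})\wto\phi_j(\cdot-c_jt)\quad\text{for every }t .\label{eq:travel}
\end{gather}
It remains to prove that $r_n\to0$ in $X$.

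Define
\[
\Gamma_N(t)=N^{2+s}\|a_N(D)E(t)\|_{Y\to Y'},\qquad\Lambda_N(T)=\int_T^\infty t\,\Gamma_N(t)\dd t .
\]
By \eqref{eq:P2}, $\Lambda_1(0)<\infty$. For $N\ge2$, interpolation between $L^1\to L^\infty$ and $L^2\to L^2$ gives $\Gamma_N(t)\le CN^{2+s}\|a_Ne^{it\xi m}\|_*^\sigma$. Put $t'=N^{1+s}t$. By \eqref{eq:P3}, $\int(1+|t'|)^6\|a_Ne^{it\xi m}\|_*\dd t'\le CN^{1+\gamma}$. Since $6\sigma>2-\sigma$, H\"older's inequality yields
\[
\Lambda_N(0)\le CN^{-s}\int_0^\infty t'\,\|a_Ne^{it\xi m}\|_*^\sigma\dd t'\le CN^{(1+\gamma)\sigma-s}.
\]
Hence $\sum_N\Lambda_N(0)<\infty$.

Write $P_N=\theta_N(D)^2$. From $g'=-E(-t)\partial_xF$ we get, for $T\ge0$ and $t_1>t+T$,
\[
\big|\langle P_N(g(t)-g(0)),g(t+T)-g(t_1)\rangle_X\big|\le C\int_0^t\!\!\int_{t+T}^{t_1}\Gamma_N(t''-t')\dd t''\dd t'\le C\Lambda_N(T).
\]
Let $t_1\to\infty$, which replaces $g(t_1)$ by $u_+$. Then sum over any set $\mathcal N$ of dyadic numbers, and put $P=\sum_{N\in\mathcal N}P_N$. Since $g(t+T)-u_+\wto0$, we may also replace $g(0)$ by $u_+$ at a cost $o(1)$. The result is
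\begin{equation}\label{eq:dd}
\limsup_{t\to\infty}\big|\langle Pb(t),E(-T)b(t+T)\rangle_X\big|\le C\sum_{N\in\mathcal N}\Lambda_N(T).
\end{equation}
Taking $T=0$ and $\mathcal N=\{N>N_0\}$, we see that the high frequencies of $b(t_n)$, and hence of $r_n$, are uniformly small in $X$ for large $n$. It is therefore enough to prove that $\langle P_Nr_n,r_n\rangle_X\to0$ for each $N$.

By \eqref{eq:vanish}, $\langle P_Nr_n,r_n\rangle_X=\langle P_Nr_n,b(t_n)\rangle_X+o(1)$. Insert
\[
b(t_n)=E(-T)b(t_n+T)+\int_0^TE(-t)\partial_xF(t_n+t)\dd t .
\]
For each $t$, \eqref{eq:vanish} gives $\|w(D)P_N\partial_xE(t)r_n\|_{L^\infty}\to0$. As $F$ is bounded in $L^1$, the integral contributes $o(1)$. In the remaining term we substitute the definition of $r_n$, and use \eqref{eq:dd} and \eqref{eq:travel}:
\[
\limsup_n\langle P_Nr_n,r_n\rangle_X\le C\Lambda_N(T)+\sum_{j=1}^J\big|\langle P_N\phi_j,E(-T)\phi_j(\cdot-c_jT)\rangle_X\big| .
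\]
By \eqref{eq:decay}, the right side tends to zero as $T\to\infty$.
\end{proof}

\section{Generic symbols}\label{sec:generic}
For an open set of symbols, \eqref{eq:close} can only be arranged on a bounded time interval. This is enough to control most times.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $\mathcal U_k$ be the interior of the set of $m\in\M$ for which $\{t:D_k(t)>1/k\}$ has upper density at most $1/k$, for every solution of size $k$ on $[0,\infty)$. We show that $\mathcal U_k$ is dense.

Let $m_0$ and $\ep$ be given, and take $\nu$ from Proposition \ref{prop:rigid}. Let $T<\infty$ and $\eta>0$. By Lemma \ref{lem:avg} and dominated convergence, for large $R$ the symbol $m=m_0+\ep w\beta_{\nu,R}$ satisfies \eqref{eq:close} with strict inequality, and also
\[
\int_{-T}^T\|a^2e^{it\xi m}-k_{A^2\rho_\nu}\|_*\dd t<1\qquad\text{for all }A\in\A_\nu .
\]
With the multipliers $a$ kept fixed, these inequalities and $\|m-m_0\|<\ep+1/\nu$ persist for all $m$ in a neighbourhood.

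Take any such $m$. Since $A$ vanishes near $\xi=0$, \eqref{eq:ibp} gives $\int_\R\|k_{A^2\rho_\nu}\|_*\dd t<\infty$. Thus $\int_{-T}^T\|a(D)^2E(t)\|_{L^1\to L^\infty}\dd t\le C$, with $C$ independent of $T$, $\eta$ and $R$. The $TT^*$ argument and Young's inequality in time give
\[
\int_0^T\|a(D)E(t)\phi\|_{L^\infty}^2\dd t\le C\|\phi\|_{L^2}^2 .
\]
By Lemma \ref{lem:duhamel}, every solution of size $k$ on $[0,T]$ satisfies $\int_0^Te_\nu\dd t\le C(T^{1/2}+\eta T)$. By Proposition \ref{prop:rigid} and Chebyshev's inequality, $D_k\le1/k$ on $[0,T]$ outside a set of measure at most
\[
2\nu+2\nu^2C(T^{1/2}+\eta T).
\]
This is at most $T/k$ if $T$ is large and $\eta$ is small. Applying it on consecutive intervals of length $T$, we conclude that $m_0+\ep w\beta_{\nu,R}\in\mathcal U_k$. As $\ep$ was arbitrarily small, $\mathcal U_k$ is dense.

By Baire's theorem, $\mathcal G=\bigcap_k\mathcal U_k$ is dense. Let $m\in\mathcal G$, and let $u$ have size $M$. The sets $\mathcal T_k=\{t:D_k(t)>1/k\}$ increase with $k$, and have upper density at most $1/k$ when $k\ge M$. Each of them therefore has density zero. If $T_k\to\infty$ fast enough, then $\mathcal T=\bigcup_k(\mathcal T_k\cap[T_k,\infty))$ has density zero as well. Lemma \ref{lem:defect} applies to every sequence $t_n\to\infty$ outside $\mathcal T$.
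\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $M<M_0$, then $J=0$ along every sequence, so $u(t)-E(t)u_+\to0$ in $X$. By the proof of Lemma \ref{lem:free} and density, $E(t)u_+\to0$ in $L^{p+1}$. If $m\geq0$, an energy that stays below a negative constant bounds $\|u(t)\|_{L^{p+1}}$ from below, and this excludes $J=0$. Finally, if $u$ is periodic up to translation, then a time translate of $u$ is a limit solution along any sequence $t_n\to\infty$. We may choose that sequence outside $\mathcal T$.
\end{proof}

\end{document}
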